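\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem*{thmMain}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\PP}{\mathbb P}
\newcommand{\res}{\upharpoonright}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\cf}{cf}

\title{The Strength of an Indestructible Measurable Cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the question of Apter and Hamkins on the consistency strength of a
measurable cardinal $\kappa$ which is indestructible under
${<}\kappa$-directed closed forcing. We prove that for every $\lambda$, such a
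cardinal is $\lambda$-supercompact in a cofinality preserving forcing
extension. This gives a lower bound inside the supercompactness hierarchy, with
no assumption on how the indestructibility was obtained. We also prove a
level-by-level version, and show that an indestructibly $(\kappa+2)$-strong
cardinal is a stationary limit of partially supercompact cardinals. Our
extensions satisfy $2^\kappa>\lambda$, and in general no forcing which
preserves $V_\kappa$ can avoid this.
\end{abstract}

\maketitle

\section{Introduction}

Indestructibility was introduced by Laver \cite{Laver}, who showed that a
supercompact cardinal $\kappa$ can be prepared so that it stays supercompact
after any ${<}\kappa$-directed closed forcing. Many applications use only that
$\kappa$ stays measurable, or even weakly compact. Yet all known constructions
of such cardinals start from a supercompact. This led Apter and Hamkins
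\cite{AHuniversal} to ask for the consistency strength of an indestructible
measurable cardinal. In \cite{AHweakly} they conjectured that already an
indestructible weakly compact cardinal is equiconsistent with a supercompact.

Two kinds of results point in this direction. The first kind concerns
particular preparations. Hamkins \cite{Lottery} proved that if the
measurability of $\kappa$ becomes indestructible after a forcing with a gap
below $\kappa$, then $\kappa$ was supercompact in the ground model. Apter and
Hamkins \cite{AHweakly} extended this to weak compactness. These theorems
assume that the universe is a forcing extension of a special form, so they do
not bound the consistency strength. The second kind comes from inner model
theory. Jensen, Schimmerling, Schindler and Steel \cite{JSSS} showed that if
$\kappa$ is weakly compact after forcing with $\mathrm{Col}(\kappa,\kappa^+)$,
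then some inner model has a proper class of strong cardinals and a proper class
of Woodin cardinals. This is a true lower bound, but it is far below a cardinal
$\kappa$ which is $\kappa^+$-supercompact.

In this paper we obtain lower bounds at the level of supercompactness by
forcing. Our main result is that one directed closed poset removes the
difference between measurability and any prescribed degree of
supercompactness:

\begin{thmMain}
Let $\kappa$ be inaccessible and let $\lambda\geq\kappa$ be a cardinal. There
is a ${<}\kappa$-directed closed, $\kappa^+$-c.c.\ poset of size
$2^{\lambda^{<\kappa}}$ which forces that if $\kappa$ is measurable, then
$\kappa$ is $\lambda$-supercompact.
\end{thmMain}

The measure produced here is an element of the extension, and it measures all
subsets of $P_\kappa\lambda$ in the extension. For the question of Apter and
Hamkins we conclude:

\begin{thmMain}
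Suppose that $\kappa$ is measurable after every ${<}\kappa$-directed closed,
$\kappa^+$-c.c.\ forcing. Then for every $\lambda$ there is a cofinality
preserving extension in which $\kappa$ is $\lambda$-supercompact.
\end{thmMain}

For instance, the consistency of an indestructible measurable cardinal implies
the consistency of a cardinal $\kappa$ which is
$\kappa^{+\kappa}$-supercompact. The bound on the size of the poset lets us
place each finite level of indestructibility between two consecutive degrees of
supercompactness:

\begin{thmMain}
Let $1\leq n<\omega$. The consistency of each of the following statements
implies the consistency of the next.
\begin{enumerate}
\item $\mathsf{GCH}$ holds and some $\kappa$ is $\kappa^{+n+1}$-supercompact.
\item There is $\kappa$ with $2^{\kappa^{+n}}=\kappa^{+n+1}$ which is
measurable after every ${<}\kappa$-directed closed forcing of size at most
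$\kappa^{+n+1}$.
\item Some $\kappa$ is $\kappa^{+n}$-supercompact.
\end{enumerate}
\end{thmMain}

If slightly more than measurability is indestructible, then partially
supercompact cardinals exist already in $V$:

\begin{thmMain}
Suppose that $\kappa$ is $(\kappa+2)$-strong after every ${<}\kappa$-directed
closed, $\kappa^+$-c.c.\ forcing. Then stationarily many $\alpha<\kappa$ are
$\alpha^{+\alpha}$-supercompact.
\end{thmMain}

We do not obtain a model with a fully supercompact cardinal, so we do not prove
the exact equiconsistency. The extension depends on $\lambda$ and satisfies
$2^\kappa>\lambda$. A model of Apter and Gitik \cite{ApterGitik} shows that in
general this inequality cannot be avoided by any forcing which leaves
$V_\kappa$ unchanged (see Proposition~\ref{prop:optimal}).

The closest earlier argument is the proof of \cite[Theorem 3]{AHweakly}. There
$2^{\lambda^{<\kappa}}$ is collapsed to $\kappa$, and weak compactness then
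provides a filter measuring the ground model subsets of $P_\kappa\lambda$. To
preserve $\lambda$, we instead label its elements by the branches of a generic
tree of height $\kappa$. This part of our poset is a version of Stewart's
forcing for adding a Kurepa tree (see \cite{JechTrees}). The proof that the
tree has no further branches is a standard one; compare the tree codings of
L\"ucke \cite{Luecke}. For each choice function on $P_\kappa\lambda$ we then
add a $\kappa$-sequence of nodes which records its values, and read this
sequence through a normal measure. Benhamou and Switzer
\cite[Proposition 6.1]{BenhamouSwitzer} read slaloms through an arbitrary
measure in a similar way to obtain covering properties of ultrapowers.

In \S\ref{sec:prelim} we fix terminology and give a criterion for
$\lambda$-supercompactness. The poset is constructed in \S\ref{sec:forcing},
where the first theorem is proved. The other three theorems are derived in
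\S\ref{sec:strength}. In \S\ref{sec:limits} we discuss the limits of the method
and pose two questions. For background on forcing and large cardinals see
\cite{Jech,Kunen}.

\section{Preliminaries}\label{sec:prelim}

We write $q\leq p$ when $q$ is the stronger condition, and we do not require a
poset to have a greatest element. A poset is \emph{${<}\kappa$-directed closed}
if every nonempty downward directed subset of size less than $\kappa$ has a
lower bound. Such a poset adds no sequences of ground model elements of length
less than $\kappa$. So for inaccessible $\kappa$ it preserves $V_\kappa$, the
inaccessibility of $\kappa$, and the sets
$P_\kappa\lambda=\{x\subseteq\lambda\mid |x|<\kappa\}$. If it is also
$\kappa^+$-c.c., then it preserves all cofinalities.

\begin{definition}
A cardinal $\kappa$ is an \emph{indestructible measurable cardinal} if every
${<}\kappa$-directed closed poset, including the trivial one, forces that
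$\kappa$ is measurable.
\end{definition}

Let ${}^\beta2$ be the set of binary sequences of length $\beta$, and let
${}^{<\alpha}2=\bigcup_{\beta<\alpha}{}^\beta2$. Recall that a normal measure
on $\kappa$ concentrates on regular uncountable cardinals. We will also use the
following well-known property.

\begin{fact}\label{fact:thread}
Let $U$ be a normal measure on $\kappa$, and let $t_\beta\in{}^\beta2$ for
$\beta<\kappa$. Then there is $z\in{}^\kappa2$ with
$\{\beta<\kappa\mid t_\beta=z\res\beta\}\in U$.
\end{fact}

Indeed, $z=[\beta\mapsto t_\beta]_U$ has length $\kappa$ and satisfies
$j_U(z)\res\kappa=z$.

Recall that $\kappa$ is \emph{$\lambda$-supercompact} if there is a
$\kappa$-complete normal fine ultrafilter on $P_\kappa\lambda$. We will
describe such an ultrafilter through the values it assigns to choice functions.

\begin{definition}
Let $\kappa$ be regular uncountable and let $\lambda\geq\kappa$. Set
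$I=\{x\in P_\kappa\lambda\mid 0,1\in x\}$. A \emph{selector} is a function
$f:I\to\lambda$ such that $f(x)\in x$ for all $x\in I$.
\end{definition}

\begin{lemma}\label{lem:criterion}
Suppose that $v$ assigns an ordinal $v(f)<\lambda$ to every selector $f$.
Assume that for every $a\in I$ and every set $F$ of fewer than $\kappa$
selectors, the set
$$B(F,a)=\{x\in I\mid a\subseteq x\text{ and }f(x)=v(f)\text{ for all }f\in F\}$$
is nonempty. Then $\kappa$ is $\lambda$-supercompact.
\end{lemma}

\begin{proof}
Since $\kappa$ is regular, the sets $B(F,a)$ are closed under intersections of
size less than $\kappa$. Hence they generate a proper $\kappa$-complete filter
$\mu$ on $P_\kappa\lambda$. This filter is fine and contains $I$. Every
selector $f$ is constant on $B(\{f\},\{0,1\})\in\mu$. The characteristic
function of a subset of $I$ is a selector, so $\mu$ is an ultrafilter. Since
all selectors are constant on sets in $\mu$, it is normal.
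\end{proof}

\section{Forcing supercompactness from measurability}\label{sec:forcing}

Throughout this section $\kappa$ is inaccessible, $\lambda\geq\kappa$ is a
cardinal, and
$$\theta=2^{|I|}=2^{\lambda^{<\kappa}}.$$
Note that $\theta^{|I|}=\theta$ and $\cf(\theta)>|I|\geq\lambda$.

\subsection{The Forcing Notion $\PP_{\kappa,\lambda}$}

We define posets $\PP_\eta$ by recursion on $\eta\leq\theta$. For each
$\zeta<\theta$, once $\PP_\zeta$ has been defined, we choose a $\PP_\zeta$-name
$\dot f_\zeta$ which is forced to be a selector with domain $\check I$. The
results up to Proposition~\ref{prop:cc} hold for any choice of these names, so
we postpone specifying them.

\begin{definition}\label{def:conditions}
A condition in $\PP_\eta$ is a tuple $p=(\alpha^p,T^p,a^p,b^p,s^p,g^p)$ such
that:
\begin{enumerate}
\item $\alpha^p<\kappa$. We call $\alpha^p$ the \emph{height} of $p$.
\item $T^p\subseteq{}^{<\alpha^p}2$ is closed under initial segments.
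\item $a^p\in I$, and $b^p=\langle b^p_\xi\mid\xi\in a^p\rangle$ is a sequence
of pairwise distinct elements of ${}^{\alpha^p}2$, all of whose proper initial
segments belong to $T^p$.
\item $s^p\in[\eta]^{<\kappa}$, and
$g^p=\langle g^p_\zeta\mid\zeta\in s^p\rangle$, where $g^p_\zeta$ is a function
on $\alpha^p$ with $g^p_\zeta(\beta)\in T^p\cap{}^\beta2$ for all
$\beta<\alpha^p$.
\end{enumerate}
For $\zeta\leq\eta$, let $p\res\zeta\in\PP_\zeta$ be obtained by replacing
$s^p$ with $s^p\cap\zeta$ and restricting $g^p$ accordingly. We say that $q$
\emph{end-extends} $p$ if
$$\alpha^p\leq\alpha^q,\quad T^p=T^q\cap{}^{<\alpha^p}2,\quad
a^p\subseteq a^q,\quad s^p\subseteq s^q,$$
and moreover $b^p_\xi\subseteq b^q_\xi$ for $\xi\in a^p$ and
$g^p_\zeta\subseteq g^q_\zeta$ for $\zeta\in s^p$.
\end{definition}

\begin{definition}\label{def:order}
Suppose that $q$ end-extends $p$. Let $R(p,q)$ be the set of regular
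uncountable cardinals $\beta$ with $\alpha^p\leq\beta<\alpha^q$. A
\emph{witness for $(p,q)$ at $\beta\in R(p,q)$} is a set $x\in I$ such that:
\begin{enumerate}
\item[(W1)] $a^p\subseteq x\subseteq a^q$.
\item[(W2)] The nodes $b^q_\xi\res\beta$ for $\xi\in x$ are pairwise distinct.
\item[(W3)] For every $\zeta\in s^p$ there is $\xi\in x$ such that
$$q\res\zeta\Vdash_{\PP_\zeta}\dot f_\zeta(\check x)=\check\xi
\qquad\text{and}\qquad g^q_\zeta(\beta)=b^q_\xi\res\beta.$$
\end{enumerate}
A \emph{witnessing sequence for $(p,q)$} is a sequence
$\langle x_\beta\mid\beta\in R(p,q)\rangle$ in which each $x_\beta$ is a
witness at $\beta$. Set $q\leq p$ if $q$ end-extends $p$ and there is a
witnessing sequence for $(p,q)$.
\end{definition}

Thus at a new regular level $\beta$, the nodes $g_\zeta(\beta)$ for
$\zeta\in s^p$ label the values of the selectors $f_\zeta$ at one common point
$x$. The point $x$ is not recorded in the condition, which is what will allow
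us to preserve $\lambda$.

The relation $q\leq p$ refers only to the posets $\PP_\zeta$ with
$\zeta\in s^p$. So the recursion is legitimate, and $\PP_\zeta$ is a suborder
of $\PP_\eta$ for $\zeta\leq\eta$.

\begin{lemma}\label{lem:basic}
Let $p,q,r\in\PP_\eta$ and $\zeta\leq\eta$.
\begin{enumerate}
\item $p\leq p\res\zeta$, and if $q\leq p$ then $q\res\zeta\leq p\res\zeta$.
\item Suppose that $r\leq q$ and $q\leq p$. A witness at $\beta$ for either
$(p,q)$ or $(q,r)$ is a witness at $\beta$ for $(p,r)$.
\end{enumerate}
In particular, $\leq$ is a partial order.
\end{lemma}

\begin{proof}
For (1), the set $R(p\res\zeta,p)$ is empty, and a witness for $(p,q)$ is a
witness for $(p\res\zeta,q\res\zeta)$.

For (2), let $x$ be a witness for $(p,q)$ at $\beta$. Then (W1) and (W2) hold
for $(p,r)$ since $r$ end-extends $q$. So does (W3), because
$r\res\nu\leq q\res\nu$ for all $\nu\in s^p$ by (1). A witness for $(q,r)$ is a
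witness for $(p,r)$ since $a^p\subseteq a^q$ and $s^p\subseteq s^q$.
Transitivity follows from $R(p,r)=R(p,q)\cup R(q,r)$.
\end{proof}

\begin{proposition}\label{prop:closed}
Each $\PP_\eta$ is ${<}\kappa$-directed closed.
\end{proposition}

\begin{proof}
Let $D\subseteq\PP_\eta$ be nonempty and directed with $|D|<\kappa$. Define the
\emph{union} $r$ of $D$ as follows. Let $\alpha^r$, $T^r$, $a^r$ and $s^r$ be
the unions of the corresponding components of the members of $D$, and let
$$b^r_\xi=\bigcup\{b^p_\xi\mid p\in D,\ \xi\in a^p\},\qquad
g^r_\zeta=\bigcup\{g^p_\zeta\mid p\in D,\ \zeta\in s^p\}.$$
By directedness these are functions with domain $\alpha^r$. Any two elements of
$a^r$ lie in a common $a^p$, so the $b^r_\xi$ are pairwise distinct. As
$\kappa$ is regular, it follows that $r$ is a condition which end-extends every
member of $D$.

We show by induction on $\eta$ that the union is a lower bound. For
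$\zeta<\eta$, the condition $r\res\zeta$ is the union of the directed set
$\{q\res\zeta\mid q\in D\}$. So by induction $r\res\zeta\leq q\res\zeta$ for all
$q\in D$. Now let $p\in D$ and $\beta\in R(p,r)$. Pick $q\in D$ with $q\leq p$
and $\beta<\alpha^q$. Then any witness for $(p,q)$ at $\beta$ is a witness for
$(p,r)$ at $\beta$.
\end{proof}

Next we show that the posets form an iteration. The difficulty is that deciding
$\dot f_\zeta$ at a witness raises the height, and this creates new witnesses.
We catch up in $\omega$ steps at each coordinate, and never change a witness
once it has been chosen.

\begin{lemma}\label{lem:projection}
Let $\zeta\leq\eta$, $p\in\PP_\eta$ and $q\in\PP_\zeta$ with
$q\leq p\res\zeta$. Then $p$ and $q$ are compatible in $\PP_\eta$.
Consequently, $\PP_\zeta$ is a complete suborder of $\PP_\eta$.
\end{lemma}

\begin{proof}
Let $\langle\nu_i\mid i<\tau\rangle$ be the increasing enumeration of
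$s^p\setminus\zeta$, and set $\nu_\tau=\eta$. Note that $\tau<\kappa$. Let
$p_i=p\res\nu_i$, so that $p_0=p\res\zeta$ and $p_\tau=p$. We construct a
decreasing sequence $\langle q_i\mid i\leq\tau\rangle$ with
$q_i\in\PP_{\nu_i}$ and $q_i\leq p_i$. We also construct witnessing sequences
$\vec x_i$ for $(p_i,q_i)$ such that $\vec x_k\subseteq\vec x_i$ for $k<i$.
Start with $q_0=q$ and any witnessing sequence $\vec x_0$.

\smallskip
\noindent\underline{Limit step}: Let $q_i$ be the union of
$\{q_k\mid k<i\}$, and let $\vec x_i=\bigcup_{k<i}\vec x_k$. Since
$s^{p_i}=\bigcup_{k<i}s^{p_k}$, the condition $q_i$ end-extends $p_i$. Let
$\beta\in R(p_i,q_i)$. For all sufficiently large $k<i$, the set
$\vec x_i(\beta)$ is a witness for $(p_k,q_k)$ at $\beta$, and hence for
$(p_k,q_i)$ by Lemma~\ref{lem:basic}(2). Every element of $s^{p_i}$ lies in
$s^{p_k}$ for some such $k$. So $\vec x_i(\beta)$ is a witness for
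$(p_i,q_i)$ at $\beta$.

\smallskip
\noindent\underline{Successor step}: Let $i<\tau$ and $\nu=\nu_i$, so that
$s^{p_{i+1}}=s^{p_i}\cup\{\nu\}$. We build a decreasing sequence
$\langle r_n\mid n<\omega\rangle$ in $\PP_\nu$ and witnessing sequences
$\vec y_n$ for $(p_i,r_n)$. Let $r_0=q_i$ and $\vec y_0=\vec x_i$. The range of
$\vec y_n$ has size less than $\kappa$. So by Proposition~\ref{prop:closed}
there is $r_{n+1}\leq r_n$ in $\PP_\nu$ which decides $\dot f_\nu(\check y)$
for every $y$ in this range. Let $\vec y_{n+1}$ be the union of $\vec y_n$ and
a witnessing sequence for $(r_n,r_{n+1})$. By Lemma~\ref{lem:basic}(2), this is
a witnessing sequence for $(p_i,r_{n+1})$.

Let $r\in\PP_\nu$ be the union of the $r_n$, and let
$\vec y=\bigcup_n\vec y_n$. Then $\vec y$ is a witnessing sequence for
$(p_i,r)$. For each $\beta\in R(p_i,r)$ there is
$\xi_\beta\in\vec y(\beta)\subseteq a^r$ such that $r$ forces that
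$\dot f_\nu$ has value $\xi_\beta$ at $\vec y(\beta)$. Obtain $q_{i+1}$ from
$r$ by adding the coordinate $\nu$, where for $\beta<\alpha^r$,
$$g^{q_{i+1}}_\nu(\beta)=\begin{cases}
g^p_\nu(\beta)&\text{if }\beta<\alpha^p,\\
b^r_{\xi_\beta}\res\beta&\text{if }\beta\in R(p_i,r),\\
b^r_0\res\beta&\text{otherwise.}
\end{cases}$$
Then $q_{i+1}\in\PP_{\nu+1}\subseteq\PP_{\nu_{i+1}}$ and $q_{i+1}\res\nu=r$, so
$q_{i+1}\leq r\leq q_i$. Moreover, $q_{i+1}$ end-extends $p_{i+1}$, and we have
arranged (W3) at $\nu$. So $\vec x_{i+1}=\vec y$ is a witnessing sequence for
$(p_{i+1},q_{i+1})$.

\smallskip
In the end $q_\tau\leq p,q$, as required. For the last assertion, we have just
shown that $p\res\zeta$ is a reduction of $p$ to $\PP_\zeta$. Also, if
$r\in\PP_\eta$ is below two members of $\PP_\zeta$, then so is $r\res\zeta$.
Hence incompatibility is preserved.
\end{proof}

\begin{lemma}\label{lem:dense}
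Let $p\in\PP_\eta$, $\gamma<\kappa$, $a\in P_\kappa\lambda$ and
$s\in[\eta]^{<\kappa}$. There is $q\leq p$ in $\PP_\eta$ with
$\alpha^q>\gamma$, $\cf(\alpha^q)=\omega$, $a\subseteq a^q$ and
$s\subseteq s^q$.
\end{lemma}

\begin{proof}
We can add all $\zeta\in s\setminus s^p$ without changing the height, by
setting $g_\zeta(\beta)=b^p_0\res\beta$.

Next, let $\xi^*<\lambda$. Define $u\in\PP_0$ of height $\alpha^p+1$ by
$$T^u=T^p\cup\{b^p_\xi\mid\xi\in a^p\},\qquad a^u=a^p\cup\{\xi^*\},\qquad
b^u_\xi=b^p_\xi\cat0\ \text{ for }\xi\in a^p,$$
and $b^u_{\xi^*}=b^p_0\cat1$ in case $\xi^*\notin a^p$. If $\alpha^p$ is
regular and uncountable, then $a^p$ is a witness for $(p\res0,u)$ at
$\alpha^p$. So in any case $u\leq p\res 0$. By Lemma~\ref{lem:projection},
there is $r\leq p$ with $\alpha^r>\alpha^p$ and $\xi^*\in a^r$.

Repeat this step, taking unions at limits, until all of $a$ has been added and
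the height exceeds $\gamma$. This takes fewer than $\kappa$ steps. Then perform
$\omega$ more steps and take the union.
\end{proof}

\begin{remark}\label{rem:free}
If $\cf(\alpha^p)=\omega$, then no witness is required at $\alpha^p$. So every
condition of height $\alpha^p+1$ which end-extends $p$ is below $p$. One such
condition is $p^+$, given by
$$T^{p^+}=T^p\cup\{b^p_\xi\mid\xi\in a^p\},\qquad
b^{p^+}_\xi=b^p_\xi\cat0,\qquad g^{p^+}_\zeta(\alpha^p)=b^p_0,$$
with $a^{p^+}=a^p$ and $s^{p^+}=s^p$.
\end{remark}

\begin{proposition}\label{prop:cc}
Each $\PP_\eta$ is $\kappa^+$-c.c.\ and has size at most $\theta$.
\end{proposition}

\begin{proof}
There are at most
$\kappa\cdot\lambda^{<\kappa}\cdot\theta^{<\kappa}=\theta$ conditions.

Suppose we are given $\kappa^+$ many conditions. After extending them by
Lemma~\ref{lem:dense}, we may assume that their heights have cofinality
$\omega$. Since $\kappa^{<\kappa}=\kappa$, the $\Delta$-system lemma and the
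pigeonhole principle give two of them, $p$ and $q$, such that:
\begin{enumerate}
\item $\alpha^p=\alpha^q=\alpha$ and $T^p=T^q$.
\item $b^p_\xi=b^q_\xi$ for all $\xi\in a^p\cap a^q$.
\item $g^p_\zeta=g^q_\zeta$ for all $\zeta\in s^p\cap s^q$.
\end{enumerate}
Define $r$ of height $\alpha+1$ by $a^r=a^p\cup a^q$, $s^r=s^p\cup s^q$ and
$$T^r=T^p\cup\{b^p_\xi\mid\xi\in a^p\}\cup\{b^q_\xi\mid\xi\in a^q\},\qquad
b^r_\xi=\begin{cases}b^p_\xi\cat0&\text{if }\xi\in a^p,\\
b^q_\xi\cat1&\text{if }\xi\in a^q\setminus a^p.\end{cases}$$
For $\zeta\in s^r$, let $g^r_\zeta$ extend whichever of $g^p_\zeta$,
$g^q_\zeta$ is defined, with $g^r_\zeta(\alpha)=b^p_0$. The $b^r_\xi$ are
pairwise distinct, so $r$ is a condition. It end-extends both $p$ and $q$, and
therefore $r\leq p,q$ by Remark~\ref{rem:free}.
\end{proof}

It remains to choose the names. By Proposition~\ref{prop:cc}, there are at most
$(\theta^\kappa)^{|I|}=\theta$ nice $\PP_\eta$-names for subsets of
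$I\times\lambda$. For $\eta<\theta$, list them as
$\langle\dot h_{\eta,\gamma}\mid\gamma<\theta\rangle$ as soon as $\PP_\eta$ has
been defined. Fix in advance a map $\pi:\theta\to\theta\times\theta$ which
takes every value unboundedly often. Suppose that $\pi(\zeta)=(\eta,\gamma)$.
If $\eta\leq\zeta$, let $\dot f_\zeta$ be a $\PP_\zeta$-name which is forced to
equal $\dot h_{\eta,\gamma}$ if the latter is a selector, and the constant
function $0$ otherwise. If $\eta>\zeta$, let $\dot f_\zeta$ name the constant
function $0$.

\begin{definition}
$\PP_{\kappa,\lambda}$ is the poset $\PP_\theta$ obtained from this choice of
names.
\end{definition}

\subsection{Normal Measures in the Generic Extension}

Let $G\subseteq\PP_{\kappa,\lambda}$ be $V$-generic. By
Propositions~\ref{prop:closed} and~\ref{prop:cc}, $V$ and $V[G]$ have the same
cofinalities, the same $V_\kappa$ and the same $I$. By
Lemma~\ref{lem:projection}, $G\cap\PP_\zeta$ is $V$-generic for $\PP_\zeta$.
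Let $f_\zeta$ be the corresponding interpretation of $\dot f_\zeta$. For
$\xi<\lambda$ and $\zeta<\theta$ set
$$T=\bigcup_{p\in G}T^p,\qquad b_\xi=\bigcup_{p\in G,\ \xi\in a^p}b^p_\xi,
\qquad g_\zeta=\bigcup_{p\in G,\ \zeta\in s^p}g^p_\zeta.$$
By a \emph{branch} of $T$ we mean an element of ${}^\kappa2$ all of whose
proper initial segments lie in $T$. By Lemma~\ref{lem:dense}, the $b_\xi$ are
pairwise distinct branches of $T$, and $g_\zeta(\beta)\in T\cap{}^\beta2$ for
all $\beta<\kappa$.

\begin{lemma}\label{lem:all}
In $V[G]$, every selector is equal to $f_\zeta$ for some $\zeta<\theta$.
Moreover, $2^\kappa=2^{|I|}=\theta$ holds in $V[G]$.
\end{lemma}

\begin{proof}
Let $f\in V[G]$ be a selector, and take a nice name for $f$ as a subset of
$I\times\lambda$. By the chain condition, this name involves at most $|I|$
conditions. Since $\cf(\theta)>|I|$, they all belong to $\PP_\eta$ for some
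$\eta<\theta$. So the name is $\dot h_{\eta,\gamma}$ for some $\gamma$, and
$f=f_\zeta$ for any $\zeta\geq\eta$ with $\pi(\zeta)=(\eta,\gamma)$.

Counting nice names gives $2^{|I|}\leq\theta$ in $V[G]$. Let
$\zeta\neq\zeta'$ be below $\theta$, and suppose that $\zeta,\zeta'\in s^p$ and
$\cf(\alpha^p)=\omega$. Modify $p^+$ by setting $g_\zeta(\alpha^p)=b^p_1$. By
Remark~\ref{rem:free} the result is below $p$, and it forces
$g_\zeta\neq g_{\zeta'}$. So by density the $g_\zeta$ are pairwise distinct
subsets of $V_\kappa$, and $2^\kappa\geq\theta$.
\end{proof}

The next lemma is the source of normality.

\begin{lemma}\label{lem:branches}
In $V[G]$, every branch of $T$ is equal to $b_\xi$ for some $\xi<\lambda$.
\end{lemma}

\begin{proof}
Suppose that $p_0$ forces that $\dot z$ is a branch of $\dot T$ different from
every $\dot b_\xi$. We build a decreasing sequence
$\langle p_n\mid n<\omega\rangle$. Since $|a^{p_n}|<\kappa$ and $\kappa$
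remains regular, there are $p_{n+1}\leq p_n$ and $\gamma_n<\kappa$ such that
$$p_{n+1}\Vdash\dot z\res\gamma_n\neq\dot b_\xi\res\gamma_n
\quad\text{for all }\xi\in a^{p_n}.$$
By Lemma~\ref{lem:dense} we may assume that $\alpha^{p_{n+1}}$ is greater than
both $\gamma_n$ and $\alpha^{p_n}$.

Let $q$ be the union of the $p_n$, and let $\alpha=\alpha^q$. Then
$\cf(\alpha)=\omega$, and $q$ forces $\dot z\res\alpha\neq b^q_\xi$ for every
$\xi\in a^q$. But $q^+\leq q$ forces
$\dot T\cap{}^\alpha2=\{b^q_\xi\mid\xi\in a^q\}$. So $q^+$ forces
$\dot z\res\alpha\notin\dot T$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
The poset $\PP_{\kappa,\lambda}$ is ${<}\kappa$-directed closed, is
$\kappa^+$-c.c., and has size $2^{\lambda^{<\kappa}}$. If $\kappa$ is
measurable in $V[G]$, then $\kappa$ is $\lambda$-supercompact in $V[G]$.
\end{theorem}

\begin{proof}
The first sentence follows from Propositions~\ref{prop:closed}
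and~\ref{prop:cc}, since there are $\theta$ choices for $s^p$.

Work in $V[G]$ and let $U$ be a normal measure on $\kappa$. For each selector
$f$, use Lemma~\ref{lem:all} to fix $\zeta(f)<\theta$ with $f=f_{\zeta(f)}$. By
Fact~\ref{fact:thread}, there is $z\in{}^\kappa2$ such that
$g_{\zeta(f)}(\beta)=z\res\beta$ for $U$-almost all $\beta$. Then
$z\res\beta\in T$ for unboundedly many $\beta$, so $z$ is a branch of $T$. By
Lemma~\ref{lem:branches}, $z=b_{v(f)}$ for some $v(f)<\lambda$. Thus
$$A_f=\{\beta<\kappa\mid g_{\zeta(f)}(\beta)=b_{v(f)}\res\beta\}\in U.$$

We check that $v$ satisfies the hypothesis of Lemma~\ref{lem:criterion}. Let
$a\in I$, and let $F$ be a set of fewer than $\kappa$ selectors. The sets
$\{v(f)\mid f\in F\}$ and $\{\zeta(f)\mid f\in F\}$ belong to $V$, by closure.
So by Lemma~\ref{lem:dense} there is $p\in G$ with
$$a\cup\{v(f)\mid f\in F\}\subseteq a^p\qquad\text{and}\qquad
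\{\zeta(f)\mid f\in F\}\subseteq s^p.$$
Since $U$ is $\kappa$-complete, there is a regular uncountable
$\beta\geq\alpha^p$ below $\kappa$ which lies in $A_f$ for every $f\in F$. Pick
$q\in G$ with $q\leq p$ and $\alpha^q>\beta$, and let $x$ be a witness for
$(p,q)$ at $\beta$. By (W1), $a\subseteq x$.

Let $f\in F$. Since $q\res\zeta(f)\in G\cap\PP_{\zeta(f)}$, clause (W3) and the
choice of $\beta$ give
$$b_{f(x)}\res\beta=g_{\zeta(f)}(\beta)=b_{v(f)}\res\beta.$$
Both $f(x)$ and $v(f)$ are elements of $x$, the latter by (W1). So $f(x)=v(f)$
by (W2). Hence $x\in B(F,a)$, as required.
\end{proof}

\section{Indestructibility and consistency strength}\label{sec:strength}

\subsection{Consistency Results}

We now apply Theorem~\ref{thm:main} to the question of Apter and Hamkins.

\begin{theorem}\label{thm:lower}
Suppose that $\kappa$ is measurable after every ${<}\kappa$-directed closed,
$\kappa^+$-c.c.\ forcing. Then for every cardinal $\lambda\geq\kappa$ there is
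a cofinality preserving extension with the same $V_\kappa$ in which $\kappa$ is
$\lambda$-supercompact. If $\kappa$ is an indestructible measurable cardinal,
then it remains one in this extension.
\end{theorem}

\begin{proof}
Force with $\PP_{\kappa,\lambda}$. By hypothesis $\kappa$ is measurable in the
extension, so it is $\lambda$-supercompact there by Theorem~\ref{thm:main}. For
the last sentence, note that a two-step iteration of ${<}\kappa$-directed
closed posets is ${<}\kappa$-directed closed.
\end{proof}

Since cofinalities are preserved, any description of $\lambda$ in terms of
cardinals and cofinalities keeps its meaning in the extension. For example:

\begin{corollary}\label{cor:con}\
\begin{enumerate}
\item If an indestructible measurable cardinal is consistent, then so is a
cardinal $\kappa$ which is $\kappa^{+\kappa}$-supercompact. The same holds with
$\kappa^{+\kappa}$ replaced by the least fixed point of the aleph function
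above $\kappa$.
\item If an indestructible measurable cardinal below an inaccessible is
consistent, then so is a cardinal $\kappa$ which is $\lambda$-supercompact for
some weakly inaccessible $\lambda>\kappa$.
\end{enumerate}
\end{corollary}

\begin{remark}
Hamkins \cite{Lottery} considered whether an arbitrary strongly compact
cardinal can be made fully indestructible, and showed that gap forcing cannot
do this. By Corollary~\ref{cor:con}, any method which succeeds would also
derive the consistency of $\kappa^{+\kappa}$-supercompactness from that of
strong compactness.
\end{remark}

For the upper bound in the level-by-level result we use the local form of the
lottery preparation.

\begin{fact}[Hamkins {\cite[\S4]{Lottery}}]\label{fact:lottery}
Assume $\mathsf{GCH}$, let $\delta>\kappa$ be regular, and let $\kappa$ be
$\delta$-supercompact. There is a forcing of size $\kappa$ after which $\kappa$
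is $\delta$-supercompact, and remains so after any further ${<}\kappa$-directed
closed forcing of size at most $\delta$.
\end{fact}

\begin{theorem}\label{thm:local}
Let $1\leq n<\omega$. The consistency of each of the following statements
implies the consistency of the next.
\begin{enumerate}
\item $\mathsf{GCH}$ holds and some $\kappa$ is $\kappa^{+n+1}$-supercompact.
\item There is $\kappa$ with $2^{\kappa^{+n}}=\kappa^{+n+1}$ which is
measurable after every ${<}\kappa$-directed closed forcing of size at most
$\kappa^{+n+1}$.
\item Some $\kappa$ is $\kappa^{+n}$-supercompact.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1) and apply Fact~\ref{fact:lottery} with $\delta=\kappa^{+n+1}$. A
forcing of size $\kappa$ preserves the cardinals above $\kappa$ and the
instances of $\mathsf{GCH}$ above $\kappa$. So (2) holds in the extension.

Assume (2) and let $\lambda=\kappa^{+n}$. By Hausdorff's formula
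$\lambda^{<\kappa}=\lambda$, so $\PP_{\kappa,\lambda}$ has size
$\kappa^{+n+1}$. Therefore it preserves the measurability of $\kappa$. By
Theorem~\ref{thm:main} it forces (3).
\end{proof}

\subsection{Consequences in the Ground Model}

We turn to two outright consequences of indestructibility.

\begin{corollary}
Under the hypothesis of Theorem~\ref{thm:lower}, for every cardinal
$\lambda\geq\kappa$ there is a $\kappa$-complete, normal, fine,
$\kappa^+$-saturated ideal on $P_\kappa\lambda$.
\end{corollary}

\begin{proof}
Let $\dot\mu$ be a $\PP_{\kappa,\lambda}$-name for a $\kappa$-complete normal
fine ultrafilter on $P_\kappa\lambda$, and let
$$J=\{X\subseteq P_\kappa\lambda\mid\ \Vdash\check X\notin\dot\mu\}.$$
This is a proper ideal, and it inherits $\kappa$-completeness, fineness and
normality from $\dot\mu$. For each $X\notin J$ choose $p_X$ forcing
$\check X\in\dot\mu$. If $X\cap Y\in J$, then $p_X$ and $p_Y$ are incompatible.
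So $J$ is $\kappa^+$-saturated by Proposition~\ref{prop:cc}.
\end{proof}

Recall that $\kappa$ is \emph{$(\kappa+2)$-strong} if there is an elementary
$j:V\to M$ with critical point $\kappa$, where $M$ is transitive and
$V_{\kappa+2}\subseteq M$. For such cardinals the large value of $2^\kappa$ in
our extension is useful, because it puts the supercompactness measure into $M$.

\begin{theorem}\label{thm:strong}
Suppose that $\kappa$ is $(\kappa+2)$-strong after every ${<}\kappa$-directed
closed, $\kappa^+$-c.c.\ forcing. Then
$$S=\{\alpha<\kappa\mid\alpha\text{ is }\alpha^{+\alpha}\text{-supercompact}\}$$
is stationary in $\kappa$.
\end{theorem}

\begin{proof}
Let $\lambda=\kappa^{+\kappa}$ and $\theta=2^{\lambda^{<\kappa}}$, and let
$G\subseteq\PP_{\kappa,\lambda}$ be $V$-generic. Membership in $S$ is decided
in $V_\kappa$, so $S$ has the same definition in $V[G]$.

Work in $V[G]$ and let $j:V[G]\to M$ witness that $\kappa$ is
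$(\kappa+2)$-strong. By Theorem~\ref{thm:main} there is a $\kappa$-complete
normal fine ultrafilter $\mu$ on $P_\kappa\lambda$. By Lemma~\ref{lem:all},
$\mu\in H(\theta^+)$ and $|V_{\kappa+1}|=\theta$. Every element of
$H(\theta^+)$ is therefore coded by a well-founded relation on a subset of
$V_{\kappa+1}$, and hence by an element of $V_{\kappa+2}$. Decoding in $M$, we
get $H(\theta^+)\subseteq M$.

It follows that $\mu\in M$ and $(\kappa^{+\kappa})^M=\lambda$. So $\kappa$ is
$\kappa^{+\kappa}$-supercompact in $M$, that is, $\kappa\in j(S)$. Hence $S$ is
stationary in $V[G]$, and so also in $V$.
\end{proof}

\section{Optimality and the size of $2^\kappa$}\label{sec:limits}

By Lemma~\ref{lem:all}, the extension in Theorem~\ref{thm:lower} satisfies
$2^\kappa>\lambda$. Supercompactness of this kind does not imply that there are
measurable cardinals below $\kappa$. Indeed, Woodin showed that the least
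measurable cardinal can be $\lambda$-supercompact with
$\kappa<\lambda<2^\kappa$; see \cite{ApterShelah}. In general one cannot do
better without changing $V_\kappa$:

\begin{proposition}\label{prop:optimal}
Relative to a supercompact cardinal, it is consistent that $\kappa$ is an
indestructible measurable cardinal which is not $2^\kappa$-supercompact in any
forcing extension with the same $V_\kappa$.
\end{proposition}

\begin{proof}
Starting from a supercompact, Apter and Gitik \cite{ApterGitik} constructed a
model in which the least measurable cardinal $\kappa$ is strongly compact, and
remains so after any ${<}\kappa$-directed closed forcing. In an extension of
this model with the same $V_\kappa$ there are still no measurable cardinals
below $\kappa$. But a cardinal $\kappa$ which is $2^\kappa$-supercompact is a
limit of measurable cardinals.
\end{proof}

The same model shows that Theorem~\ref{thm:strong} fails if
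$(\kappa+2)$-strongness is replaced by measurability.

\begin{remark}
Measurability cannot be replaced by weak compactness in the hypothesis of
Theorem~\ref{thm:lower}. Hamkins and Johnstone \cite{HJ} showed that set
forcing can make a strongly unfoldable cardinal $\kappa$ indestructible under
all ${<}\kappa$-closed forcing which preserves $\kappa^+$. This can be done
over $L$, and no set forcing extension of $L$ has a measurable cardinal.
\end{remark}

What separates our lower bound from a fully supercompact cardinal is a problem
which no longer mentions indestructibility:

\begin{question}
Suppose that $\kappa$ is $\lambda$-supercompact, where $\lambda>\kappa$ is
weakly inaccessible. Does it follow that a supercompact cardinal is consistent?
\end{question}

By Corollary~\ref{cor:con}(2), a positive answer would derive the consistency
of a supercompact from one indestructible measurable cardinal below an
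inaccessible. Finally, our argument uses a measure on all subsets of $\kappa$,
so it leaves open the weakly compact case of the conjecture in \cite{AHweakly}.

\begin{question}
Suppose that $\kappa$ is weakly compact after every ${<}\kappa$-directed closed
forcing. Is it then consistent that some $\alpha$ is $\alpha^+$-supercompact?
\end{question}

\end{document}
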